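# Nearly Maximal Entanglement Is Essential in a Deutsch-like Quantum Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Goswami, Bao and Panigrahi gave a problem on two black boxes for which entanglement lowers the number of queries from three to two. Here we give a Deutsch-like problem on two black boxes with $O(n)$-bit inputs for which the gap is exponential. With entanglement it is solved with certainty in three queries, or with bounded error in two. Without entanglement it needs $2^{\Omega(n)}$ queries, even with bounded error, arbitrary separable mixed states and unlimited workspace. We also determine how much entanglement is required. With polynomially many queries and qubits, the max-relative entropy of entanglement must reach $n-O(\log n)$, and $n$ suffices. It follows that, relative to an oracle, quantum computers confined to separable mixed states are not universal.

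**Keywords:** quantum entanglement; separable states; query complexity; Deutsch's problem.

## Introduction

Quantum algorithms, from those of Deutsch and Jozsa [1] and Bernstein and Vazirani [2] to those of Simon and Shor [3], raise the question of which physical resource produces their speedup. Entanglement is the natural candidate.

For pure states much is understood. Jozsa and Linden [4] and Vidal [5] showed that pure-state circuits with small entangled blocks or small Schmidt rank can be simulated classically. Some query advantages nevertheless survive without entanglement [6–8], and the entanglement entropy of a universal computer can be kept inverse-polynomially small [9].

The power of separable *mixed* states was left open in [4], and it is one of Aaronson's semi-grand challenges [10]. The decompositions into product states before and after an operation can be unrelated, so one cannot follow a single product state through the computation. Linden and Popescu [11] and Braunstein and Pati [12] obtained limitations for pseudo-pure states. A classical simulation was proposed for separable circuits with one clean qubit [13], but Mansell found a gap in its proof [14]. Girish proved exponential query lower bounds for algorithms with few clean qubits [15], a restriction on purity that general separable algorithms do not obey.

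Our starting point is the work of Huang *et al.* [16], who separate two queries with entanglement from three without it. Their argument treats exact algorithms on pure product states of three qubits. To our knowledge, no superpolynomial separation from general separable mixed-state algorithms was known.

Here we prove an exponential separation, together with a nearly tight bound on the entanglement required. The problem uses Fourier sampling [2]. Our hard instances are modelled on Fourier fishing and Forrelation [17] and their squared and spectral variants [18]. The proof uses the hybrid argument [19] and the entropy argument for random access codes [20]. Its new step shows that, just before or just after a sufficiently coherent query, the state depends on the black box in a way that no weakly entangled state can.

## Theory

### The problem and the algorithm

The Deutsch–Jozsa problem asks whether a function is constant or balanced under the uniform distribution. We let a second black box determine the distribution.

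Let $N=2^n$. Alice has black boxes for
$$f:\{0,1\}^n\to\{0,1\},\qquad g:\{0,1\}^n\times\{0,1\}^{3n}\to\{0,1\}.$$
Write $f_x=(-1)^{f(x)}$ and $\hat f(y)=N^{-1}\sum_x(-1)^{x\cdot y}f_x$. By Parseval's identity, $\pi_f(y,k)=\hat f(y)^2/N^3$ is a probability distribution. The function $f$ is arbitrary. Alice is promised one of the following cases and must decide which holds:

- $g$ is the constant $0$;
- $g$ is *balanced*, meaning that $g(y,k)=1$ with probability exactly $1/2$ under $\pi_f$.

She can proceed as follows, with the answer qubit in $|-\rangle$.

- Starting from $|0^{4n}\rangle$, apply Hadamard gates to all $4n$ qubits, query $f$, and apply Hadamard gates to the first $n$. This gives $N^{-3/2}\sum_{y,k}\hat f(y)|y,k\rangle$.
- Query $g$.
- Undo the first step and measure.

The final amplitude of $|0^{4n}\rangle$ is $\sum_{y,k}\pi_f(y,k)(-1)^{g(y,k)}$. It equals $1$ in the constant case and $0$ in the balanced case, so three queries decide the problem with certainty.

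One query to each box suffices for error $1/3$. Alice measures $(y,k)$ after the first step and evaluates $g(y,k)$ classically. She answers "balanced" if the value is $1$, and otherwise does so with probability $1/3$.

### The model and the theorems

A general algorithm acts on $m$ qubits. These include $n$ *address qubits* holding $x$ or $y$, the $3n$ qubits holding $k$, an answer qubit, and a selector qubit that chooses the box. Let $P_x$ project onto selector $0$, address $x$ and answer $|-\rangle$. Let $P'_{y,k}$ project onto selector $1$, input $(y,k)$ and answer $|-\rangle$. The usual XOR query is then
$$U_{f,g}=\mathbb 1-2\sum_{f(x)=1}P_x-2\sum_{g(y,k)=1}P'_{y,k}.$$

The algorithm starts in a fixed state, makes $T$ queries with arbitrary fixed quantum channels between them, and measures. It *solves* the problem if it errs with probability at most $1/3$ on every promised input. Its *query states* are the $m$-qubit density matrices immediately before and immediately after each query.

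A state is *fully separable* if it is a mixture of products of one-qubit states. Define
$$R(\rho)=\min\{R:\ \rho\le R\sigma\ \text{for some fully separable state }\sigma\}.$$
Then $\log_2R(\rho)$ is the max-relative entropy of entanglement [21].

For $1\le\ell\le n/2$, an *$\ell$-cut* is a bipartition of the $m$ qubits with at least $\ell$ address qubits on each side. Define $R_\ell(\rho)$ in the same way as $R(\rho)$, but let $\sigma$ be any mixture of pure states that each factorize across some $\ell$-cut. A state with large $R_\ell$ is highly entangled across all $\ell$-cuts at once.

Throughout, $c$ denotes positive absolute constants whose value may change.

**Theorem 1.** *Suppose an algorithm solves the problem, and all its query states are fully separable whenever $g\equiv0$. Then, for any number of qubits,*
$$T\ge c\,(2^n/n^2)^{1/33}.$$

**Theorem 2.** *Every algorithm that solves the problem with $T$ queries and $m$ qubits satisfies*
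$$\text{(a)}\ \ \max_\rho R(\rho)\ge\frac{c\,2^n}{T^{32}\,m\log m},\qquad\qquad \text{(b)}\ \ \max_\rho R_\ell(\rho)\ge\frac{c\,2^\ell}{T^{32}\,m}$$
*for all $1\le\ell\le n/2$. The maxima are over its query states on inputs with $g\equiv0$.*

We prove three lemmas first. Lemma 1 shows that a successful algorithm makes a highly coherent query. Lemma 2 shows that a state adjacent to that query is correlated with many independent bits of $f$. Lemma 3 limits such correlations.

We may assume $T^{32}\le c_0N$ for a small absolute constant $c_0$, since otherwise both theorems are trivial. Put $U_f=U_{f,0}$. On input $(f,0)$, let $\rho_t^f$ be the state before query $t$, and let $\tilde\rho_t^f=U_f\rho_t^fU_f$ be the state after it.

Purifying the initial state and dilating the channels gives purifications $\psi_t^f$, with $t=T+1$ denoting the final state. Suppose the boxes are changed on a set of entries with total projector $P$. Telescoping over the queries shows that the new purifications $\psi'_t$ obey [19]
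$$\|\psi'_t-\psi_t^f\|\le2\sum_{s<t}\|P\psi_s^f\|.\tag{1}$$

For $J\subseteq\{0,1\}^n$, put $P_J=\sum_{x\in J}P_x$. Every operator $X$ satisfies
$$\sum_{x\in J}\|P_xX\|_1\le\sqrt{|J|}\,\|P_JX\|_1.\tag{2}$$
When $P_JX$ has rank one this is Cauchy–Schwarz, and the singular value decomposition gives the general case. We measure the coherence of a query by
$$\kappa(\rho)=N^{-1/2}\sum_x\|P_x\rho\|_1\le1.$$

### A successful algorithm makes a coherent query

**Lemma 1.** *If the algorithm solves the problem, then $\kappa(\rho_t^h)\ge c/T^4$ for some function $h$ and some $t\le T$.*

*Proof.* Put $\delta=(108T)^{-2}$ and $L=100/\sqrt\delta$. Our assumption on $T$ gives $\delta N\ge10^4$.

Let the set $B$ contain each $y\in\{0,1\}^n$ independently with probability $\delta$. Let $Y_y=L\xi_y$ for $y\in B$ and $Y_y=0$ otherwise, where the $\xi_y$ are independent standard Gaussians. Put $G_x=N^{-1/2}\sum_y(-1)^{x\cdot y}Y_y$. Given these variables, draw the signs $f_x$ independently with means $\tanh G_x$.

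*Step 1: $B$ often carries most of the Fourier weight.* Let $w=\sum_{y\in B}\hat f(y)^2$. We have
$$\sum_xf_xG_x=\sqrt N\sum_{y\in B}\hat f(y)Y_y,\qquad \mathbb E\|Y\|^2=10^4N.$$
Cauchy–Schwarz therefore gives $\mathbb E\sum_xf_xG_x\le100N\sqrt{\mathbb Ew}$.

Given $B$, the variable $G_x$ is a centred Gaussian of variance $10^4Z$, where $Z=|B|/(\delta N)$. Also
$$\mathbb E\sqrt Z\ge1-\mathbb E|Z-1|\ge1-(\delta N)^{-1/2}\ge0.99.$$
Since $u\tanh u\ge|u|-1/2$, we get $\mathbb Ef_xG_x\ge99\sqrt{2/\pi}-1/2>78$. Hence $\mathbb Ew\ge0.6$. As $w\le1$, it follows that $\Pr[w\ge0.55]\ge1/9$.

*Step 2: a balanced $g$ supported almost entirely on $B$.* Suppose $w\ge0.55$. The numbers $e_y=N^2\hat f(y)^2$ are nonnegative integers with sum $N^2$. We construct integers $0\le d_y\le N^3$ such that
$$\sum_ye_yd_y=N^5/2,\qquad d_y<N^2\ \text{ for }y\notin B.$$

Start with $d_y=N^3/2$ for all $y$. While some $y\notin B$ has $d_y\ge N^2$, choose $y'\in B$ with $e_{y'}>0$ and $d_{y'}\le N^3-N^2$. Such a $y'$ exists, since otherwise $\sum_y e_yd_y\ge0.55(1-1/N)N^5>N^5/2$. Decrease $d_y$ by $e_{y'}$ and increase $d_{y'}$ by $e_y$. This preserves the weighted sum and strictly decreases $\sum_{y\notin B}d_y$, so the process ends.

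For each $y$, set $g(y,k)=1$ on a uniformly random set of $d_y$ values of $k$. Then $g$ is exactly balanced.

*Step 3: the algorithm must find $B$.* Put $p_{t,y}(f)=\sum_k\operatorname{Tr}(P'_{y,k}\rho_t^f)$ and $q_t=\sum_{y\in B}p_{t,y}(f)$. Averaged over the random sets in Step 2, the weight of $\psi_t^f$ on the entries with $g=1$ is at most $q_t+1/N$.

When $w\ge0.55$, the acceptance probabilities on $(f,g)$ and $(f,0)$ differ by at least $1/3$. The final purifications are then at distance at least $1/3$. By (1) and Jensen's inequality,
$$\frac1{27}\le2\sum_{t=1}^T\sqrt{\mathbb Eq_t+1/N}.$$
So some $t$ has $\mathbb Eq_t\ge4\delta-1/N\ge3\delta$. Fix this $t$.

*Step 4: finding $B$ requires coherence.* Let $F_y(Y)=\mathbb E[p_{t,y}(f)\mid Y]$. This is a polynomial in the variables $\tanh G_x$, so it is smooth with bounded derivatives. For a standard Gaussian $\xi$ and a smooth $\varphi$ with bounded derivative,
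$$\mathbb E\varphi(\xi)-\varphi(0)\le\int_{\mathbb R}|\varphi'(u)|\Pr[\xi>|u|]\,du\le2\,\mathbb E|\varphi'(\xi)|,$$
because $\Pr[\xi>|u|]\le e^{-u^2/2}/2$. Apply this to $F_y$ as a function of $\xi_y$, with $y\in B$ and the other coordinates fixed. We obtain
$$\mathbb E[1_{y\in B}F_y]\le\frac{\delta}{1-\delta}\,\mathbb E[1_{y\notin B}F_y]+2L\,\mathbb E\left|\frac{\partial F_y}{\partial Y_y}\right|.\tag{3}$$

Let $f^{\oplus x}$ be $f$ with entry $x$ flipped. The chain rule and $|\tanh'|\le1$ give
$$\left|\frac{\partial F_y}{\partial Y_y}\right|\le\frac1{2\sqrt N}\sum_x\mathbb E\Big[\,|p_{t,y}(f)-p_{t,y}(f^{\oplus x})|\ \Big|\ Y\Big].$$
The $p_{t,y}$ are probabilities of disjoint outcomes of one measurement. Summing (3) over $y$ therefore yields
$$3\delta\le\mathbb Eq_t\le2\delta+\frac L{\sqrt N}\,\mathbb E\sum_x\big\|\rho_t^f-\rho_t^{f^{\oplus x}}\big\|_1.\tag{4}$$

For a projector $P$,
$$(\mathbb 1-2P)\rho(\mathbb 1-2P)-\rho=-2P\rho(\mathbb 1-P)-2(\mathbb 1-P)\rho P,$$
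which has trace norm at most $4\|P\rho\|_1$. Channels contract trace distance, so telescoping gives
$$\big\|\rho_t^f-\rho_t^{f^{\oplus x}}\big\|_1\le4\sum_{s<t}\|P_x\rho_s^f\|_1.$$
Inserting this in (4) gives $\delta\le4L\sum_{s<t}\mathbb E\,\kappa(\rho_s^f)$. Hence $\kappa(\rho_s^f)\ge\delta/(4LT)=c/T^4$ for some $f$ and $s$. ∎

### A coherent query leaves an imprint of the black box

For $J\subseteq\{0,1\}^n$ and $z\in\{\pm1\}^J$, let $h[z]$ be the function with signs $z$ on $J$ that agrees with $h$ elsewhere. Every $(h[z],0)$ satisfies the promise. For a family of states $\tau^z$, with $z$ uniformly random, define
$$\Lambda(\tau)=\sum_{x\in J}\big\|\mathbb E_z[z_xP_x\tau^z]\big\|_1.$$

**Lemma 2.** *Let $h$ and $t$ be as in Lemma 1. For some $J$, one of the two families $\tau^z=\rho_t^{h[z]}$ and $\tau^z=\tilde\rho_t^{h[z]}$ satisfies*
$$\Lambda(\tau)\ge c\sqrt N/T^{16}.$$

*Proof.* Let $\gamma=c/T^4$ be the bound of Lemma 1, and put $\eta=(\gamma/40T^2)^2$. Then $\eta\le1/2$, and our assumption on $T$ gives $\eta N\ge1$. Let $J$ contain each $x$ independently with probability $\eta$. Write $f=h[z]$, and omit the index $t$.

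For $x\in J$, define
$$A_x=\mathbb E_z[z_xP_x\rho^f],\qquad\tilde A_x=\mathbb E_z[z_xP_x\tilde\rho^f]=\mathbb E_z[P_x\rho^fU_f].$$
The last equality uses $P_xU_f=z_xP_x$.

Let $f^{(x)}$ be $f$ with entry $x$ reset to its value in $h$. For $x\in J$, averaging with weight $1+h_xz_x$ amounts to conditioning on $z_x=h_x$. Thus $\mathbb E_z[P_x\rho^{f^{(x)}}]=\mathbb E_z[P_x\rho^f]+h_xA_x$, and so
$$P_x\rho^h=h_xA_x+\tilde A_xU_h+\mathbb E_z\big[P_x\rho^f(\mathbb 1-U_fU_h)\big]+\mathbb E_z\big[P_x(\rho^h-\rho^{f^{(x)}})\big].\tag{5}$$
We take trace norms in (5), sum over $x\in J$, and average over $J$. The left side gives $\eta\sqrt N\kappa(\rho^h)\ge\eta\gamma\sqrt N$.

To bound the last two terms, put $\Delta=2\sum_{s=1}^T\|P_J\psi_s^h\|$. By (1), both $\|\psi_t^f-\psi_t^h\|$ and $\|P_J\psi_t^f\|$ are at most $\Delta$. Cauchy–Schwarz gives
$$\Delta^2\le4T\sum_s\sum_{x\in J}\|P_x\psi_s^h\|^2.$$
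The vectors $\psi_s^h$ do not depend on $J$, and $\mathbb E[\sqrt{|J|}\mid x\in J]\le\sqrt{1+\eta N}$. Therefore
$$\mathbb E\Delta\le2T\sqrt\eta,\qquad\mathbb E\big[\sqrt{|J|}\,\Delta^2\big]\le4T^2\eta\sqrt{2\eta N}.$$

The operator $\mathbb 1-U_fU_h$ is twice a subprojector of $P_J$. By (2), the third term of (5) contributes at most
$$2\,\mathbb E\big[\sqrt{|J|}\operatorname{Tr}(P_J\rho^f)\big]\le2\,\mathbb E\big[\sqrt{|J|}\,\Delta^2\big]\le12T^2\eta^{3/2}\sqrt N.$$

The function $f^{(x)}$ is independent of the event $x\in J$, and it equals $f$ when $x\notin J$. So the fourth term contributes at most
$$\frac\eta{1-\eta}\,\mathbb E\sum_{x\notin J}\|P_x(\rho^h-\rho^f)\|_1\le2\eta\sqrt N\cdot2\,\mathbb E\Delta\le8T\eta^{3/2}\sqrt N.$$

Together these are at most $20T^2\eta^{3/2}\sqrt N=\eta\gamma\sqrt N/2$. Hence some $J$ satisfies
$$\sum_{x\in J}\big(\|A_x\|_1+\|\tilde A_x\|_1\big)\ge\eta\gamma\sqrt N/2=c\sqrt N/T^{16}.$$
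One of the two families accounts for at least half of this sum. ∎

### Weakly entangled states cannot carry the imprint

The next lemma is a weighted form of the random access code bound [20]. Information is measured in nats.

**Lemma 3.** *Let $z\in\{\pm1\}^J$ be uniform. Encode it in a state $\sum_\lambda|\lambda\rangle\langle\lambda|\otimes\omega_\lambda^z$ of a finite classical label $\lambda$ and a quantum system $D$, and let $I=I(z:\lambda D)$. If $\alpha_{\lambda,x}\ge0$ and $\sum_x\alpha_{\lambda,x}^2\le1$ for every $\lambda$, then*
$$\sum_{\lambda,x}\alpha_{\lambda,x}\big\|\mathbb E_z[z_x\omega_\lambda^z]\big\|_1\le\sqrt{2I}.$$

*Proof.* Let $p_\lambda=\mathbb E_z\operatorname{Tr}\omega_\lambda^z$ and $b_{\lambda,x}=\|\mathbb E_z[z_x\omega_\lambda^z]\|_1$. Discard labels with $p_\lambda=0$.

Given $\lambda$, compare the joint state of $(z_x,D)$ with the product of a uniform bit and the conditional state of $D$. Their difference has trace norm $b_{\lambda,x}/p_\lambda$. Their relative entropy, averaged over $\lambda$, is $I(z_x:\lambda D)$. Pinsker's inequality gives
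$$I(z_x:\lambda D)\ge\sum_\lambda\frac{b_{\lambda,x}^2}{2p_\lambda}.$$
The bits $z_x$ are independent, so strong subadditivity gives $\sum_xI(z_x:\lambda D)\le I$. By Cauchy–Schwarz,
$$\sum_{\lambda,x}\alpha_{\lambda,x}b_{\lambda,x}\le\Big(\sum_{\lambda,x}p_\lambda\alpha_{\lambda,x}^2\Big)^{1/2}\Big(\sum_{\lambda,x}\frac{b_{\lambda,x}^2}{p_\lambda}\Big)^{1/2}\le\sqrt{2I}.\qquad∎$$

From now on, $\tau^z$ is the family given by Lemma 2. We use the standard fact that the unit sphere of $\mathbb C^2$ has an $\varepsilon$-net of at most $(1+2/\varepsilon)^4$ points.

*Proof of Theorem 1.* Let $D$ consist of all qubits other than the address qubits. Decompose each $\tau^z$ into pure product states, and round each address qubit to a fixed net with $\varepsilon=1/(n\sqrt N)$. This gives states
$$\tau'^z=\sum_a|a\rangle\langle a|\otimes\omega_a^z,$$
where $a$ ranges over a fixed set of $e^{O(n^2)}$ unit vectors. The state $\tau'^z$ has the same marginal on $D$ as $\tau^z$, and $\|\tau^z-\tau'^z\|_1\le2/\sqrt N$.

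Apply (2), and then Lemma 3 with $a$ as the classical label:
$$\Lambda(\tau)\le2+\sum_{a,x}|\langle x|a\rangle|\,\big\|\mathbb E_z[z_x\omega_a^z]\big\|_1\le2+\sqrt{2I(z:aD)}.$$
Since the label is classical, $I(z:aD)\le I(z:D)+O(n^2)$.

Each query is affine in $z$. The purification of $\tau^z$ is therefore a vector-valued polynomial in $z$ of degree at most $T$, and these purifications span a space of dimension at most $(N+1)^T$. Holevo's bound and data processing give $I(z:D)\le T\ln(N+1)$, whatever the size of $D$.

Thus $\Lambda(\tau)^2=O(n^2T)$. Lemma 2 now gives $T^{33}\ge cN/n^2$. ∎

*Proof of Theorem 2.* Let $R$ be the maximum in (a) or in (b). Call a unit vector *admissible* if it is a product of one-qubit states in case (a), or factorizes across some $\ell$-cut in case (b).

By trace-norm duality there are unitaries $V_x$, independent of $z$, such that
$$\Lambda(\tau)=\mathbb E_z\operatorname{Tr}(M^z\tau^z),\qquad M^z=\sum_{x\in J}z_xC_x,\qquad C_x=V_xP_x.$$
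We have $\tau^z\le R\sigma^z$ for a mixture $\sigma^z$ of admissible vectors. Hence
$$|\operatorname{Tr}(M^z\tau^z)|^2\le\operatorname{Tr}(M^z\tau^zM^{z\dagger})\le R\operatorname{Tr}(M^z\sigma^zM^{z\dagger}).$$
With Lemma 2, this gives
$$\frac{c\sqrt N}{T^{16}}\le\sqrt R\;\Gamma,\qquad\Gamma=\mathbb E_z\max_{v\text{ admissible}}\|M^zv\|.\tag{6}$$

We bound $\Gamma$ by encoding the maximizers in a small system. For a vector $e$ with $\|e\|\le1$, adjoin two orthogonal levels $|{\perp}\rangle,|\top\rangle$ to its space and define the unit vector
$$e^+=\big(|{\perp}\rangle+e+\sqrt{1-\|e\|^2}\,|\top\rangle\big)/\sqrt2.$$

**Case (a).** Round each qubit of $v$ to a net with $\varepsilon=1/(2m)$. The rounding error is a sum of $m$ product vectors, each of norm at most $1/(2m)$. So the maximum in (6) is at most twice the maximum over the $e^{O(m\log m)}$ products of net points.

For each $z$, choose a maximizing product of net points $v$ and a unit vector $r$ with $\langle r|M^z|v\rangle=\|M^zv\|$. Encode $z$ by the label $\lambda=v$ and the state $r^+$.

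Put $\alpha_{v,x}=\|P_xv\|$, and drop the terms where it vanishes. The operator $C_x|v\rangle\langle{\perp}|/\alpha_{v,x}$ is a contraction determined by $v$ and $x$. Its expectation in $r^+$ is $\langle r|C_x|v\rangle/(2\alpha_{v,x})$. Lemma 3 therefore gives
$$\mathbb E_z\langle r|M^z|v\rangle\le2\sqrt{2I}.$$
Here $I$ is at most the logarithm of the total dimension of the encoding, which is $O(m\log m)$. So $\Gamma^2=O(m\log m)$, and (6) proves (a).

**Case (b).** For each $z$, choose a maximizer $v=u\otimes u'$ and a unit vector $r$ as before. The cut splits an address as $x=(i,j)$. The indices $i$ and $j$ take $N_1$ and $N_2$ values, where $N_1,N_2\le N/2^\ell$. Let $u_i$ and $u'_j$ be the components of $u$ and $u'$ with these partial addresses. Then $C_xv=C_x(u_i\otimes u'_j)$.

Round the norms of the components upward:
$$\alpha_i=\frac{\lfloor\sqrt{N_1}\,\|u_i\|\rfloor+1}{\sqrt{N_1}},\qquad\beta_j=\frac{\lfloor\sqrt{N_2}\,\|u'_j\|\rfloor+1}{\sqrt{N_2}}.$$
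Then $\|\alpha\|_2,\|\beta\|_2\le2$. The numerators of the $\alpha_i$ are $N_1$ positive integers with sum at most $2N_1$. So $\alpha$ has at most $4^{N_1}$ possible values, and likewise $\beta$ has at most $4^{N_2}$.

Encode $z$ by the label $\lambda=(\text{cut},\alpha,\beta)$ and the state
$$\bigotimes_i(u_i/\alpha_i)^+\ \otimes\ \bigotimes_j(u'_j/\beta_j)^+\ \otimes\ r^+.$$
There are at most $2^m$ cuts. The state has $N_1+N_2+1$ registers, each of dimension at most $2^m+2$. After padding to a common dimension, we get $I=O(mN/2^\ell)$.

For $x=(i,j)\in J$, let $O_x$ act on registers $i$, $j$ and the last register by
$$e\otimes e'\otimes|{\perp}\rangle\ \longmapsto\ |{\perp}\rangle\otimes|{\perp}\rangle\otimes C_x(e\otimes e').$$
Here $e,e'$ lie in the original spaces, and $O_x$ is zero on the orthogonal complement of all such vectors. It is a contraction determined by $x$ and the cut. Its expectation in the encoding is $\langle r|C_x|v\rangle/(8\alpha_i\beta_j)$.

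Lemma 3 with weights $\alpha_i\beta_j/4$ gives $\Gamma\le32\sqrt{2I}$. Hence $\Gamma^2=O(mN/2^\ell)$, and (6) proves (b). ∎

## Requirements for any realization

We report no experiment. The theorems instead constrain every device that solves the problem. In this section "efficient" means that $T$ and $m$ are polynomial in $n$.

**The amount of entanglement.** By Cauchy–Schwarz, a pure state of Schmidt rank $\chi$ is at most $\chi$ times its dephasing in the Schmidt basis, and that dephasing is separable. In the two-query algorithm only the address qubits become entangled, so $R\le2^n$ and $R_\ell\le2^\ell$ on all inputs. Theorem 2 is therefore nearly tight, as Table I shows.

| Quantity | Every efficient algorithm reaches | The two-query algorithm uses at most |
|---|---|---|
| $\log_2R$ | $n-O(\log n)$ | $n$ |
| $\log_2R_\ell$ | $\ell-O(\log n)$ | $\ell$ |
| Bond dimension | $2^{n/2}/\mathrm{poly}(n)$ | $2^{n/2}$ |
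| Size of an entangled block | $n-O(\log n)$ | $n$ |

*Table I. Necessary and sufficient entanglement. The last two lower bounds hold for every decomposition of some query state into pure states.*

For the third row, a matrix product state of bond dimension $\chi$, in any qubit order, has Schmidt rank at most $\chi$ across some $\lfloor n/2\rfloor$-cut. Any mixture of such states thus has $R_{\lfloor n/2\rfloor}\le\chi$.

For the fourth row, choose $\ell=O(\log n)$ so that the bound in Theorem 2(b) exceeds $1$. For large $n$ we have $\ell\le n/3$. A product of blocks of at most $n-\ell$ qubits then factorizes across an $\ell$-cut. Indeed, if some block has at least $\ell$ address qubits, take it as one side. Otherwise collect blocks until they first hold at least $\ell$ address qubits, at which point they hold fewer than $2\ell$. Mixtures of such products have $R_\ell=1$, so some query state is not of this form.

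**Small perturbations.** By (2), changing each $\tau^z$ by $\varepsilon$ in trace norm changes $\Lambda$ by at most $\varepsilon\sqrt N$. Theorem 2 therefore still holds if each query state is replaced by any state within trace norm $c/T^{16}$ of it.

**Fourier sampling.** Suppose an algorithm samples from $\hat f(y)^2$ within total variation distance $1/10$ for every $f$. Run it three times. After each run, reset its workspace, choose $k$ uniformly and evaluate $g(y,k)$ classically. This detects a balanced $g$ with probability at least $1-0.6^3>2/3$ and adds no entanglement. Both theorems therefore also hold for Fourier sampling.

**Corollary.** *Relative to some oracle, BQP contains a language that no polynomial-time uniform family of quantum circuits decides with bounded error while keeping its query states fully separable.*

*Proof.* The oracle holds a promised pair $(f_n,g_n)$ for each $n$, and each oracle gate addresses one value of $n$. The language $\{1^n:g_n\not\equiv0\}$ is then in BQP relative to the oracle.

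Start with all functions zero, and enumerate the polynomial-time uniform circuit families. For each family, choose a large $n$ beyond all lengths frozen so far. Queries at other lengths act as fixed channels. By Theorem 1, some promised pair $(f_n,g_n)$ makes the circuit on input $1^n$ either err with probability above $1/3$ or pass through an entangled query state. Install that pair, and freeze length $n$ and all lengths that the circuit addresses. The resulting oracle defeats every family. ∎

## Conclusions

The gap of two queries against three in [16] becomes, for a different Deutsch-like problem, a gap of a constant against $2^{\Omega(n)}$. The lower bound covers all separable mixed states, bounded error and any amount of workspace. For efficient algorithms, the required entanglement is determined up to an additive $O(\log n)$.

We have not optimized the exponents $1/33$ and $32$. Our results show that separable mixed-state computers fall short of general quantum computers in the black-box setting. They do not decide whether such computers can be simulated classically, which is the question asked in [4,10].

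## References

1. D. Deutsch, Proc. R. Soc. Lond. A **400**, 97 (1985); D. Deutsch and R. Jozsa, *ibid.* **439**, 553 (1992).
2. E. Bernstein and U. Vazirani, SIAM J. Comput. **26**, 1411 (1997).
3. D. R. Simon, SIAM J. Comput. **26**, 1474 (1997); P. W. Shor, *ibid.* **26**, 1484 (1997).
4. R. Jozsa and N. Linden, arXiv:quant-ph/0201143.
5. G. Vidal, Phys. Rev. Lett. **91**, 147902 (2003).
6. D. A. Meyer, arXiv:quant-ph/0007070.
7. E. Biham, G. Brassard, D. Kenigsberg and T. Mor, Theor. Comput. Sci. **320**, 15 (2004).
8. D. Kenigsberg, T. Mor and G. Ratsaby, arXiv:quant-ph/0511272.
9. M. Van den Nest, Phys. Rev. Lett. **110**, 060504 (2013).
10. S. Aaronson, *Ten Semi-Grand Challenges for Quantum Computing Theory* (2005), scottaaronson.com/writings/qchallenge.html.
11. N. Linden and S. Popescu, arXiv:quant-ph/9906008.
12. S. L. Braunstein and A. K. Pati, arXiv:quant-ph/0008018.
13. M. Yoganathan and C. Cade, arXiv:1907.08224.
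14. C. W. Mansell, arXiv:2611.05046.
15. U. Girish, arXiv:2510.06385.
16. H.-L. Huang, A. K. Goswami, W.-S. Bao and P. K. Panigrahi, arXiv:1706.09489.
17. S. Aaronson, *BQP and the polynomial hierarchy*, STOC 2010; R. Raz and A. Tal, *Oracle separation of BQP and PH*, STOC 2019.
18. R. Bassirian, A. Bouland, B. Fefferman, S. Gunn and A. Tal, arXiv:2111.14846; J. Bostanci, J. Haferkamp, C. Nirkhe and M. Zhandry, arXiv:2511.09551.
19. C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani, SIAM J. Comput. **26**, 1510 (1997).
20. A. Nayak, *Optimal lower bounds for quantum automata and random access codes*, FOCS 1999.
21. N. Datta, IEEE Trans. Inf. Theory **55**, 2816 (2009).
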